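# Effective bounds for symmetric Gröbner bases, and Ackermann-completeness of symmetric ideal membership

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R_n=K[x_{a,i}:1\le a\le c,\ 1\le i\le n]$ and $R=\bigcup_nR_n$. The group $\mathfrak S_\infty$ permutes the *columns* $i$, and an ideal stable under it is *symmetric*. We use the lexicographic order in which $x_{a,i}<x_{b,j}$ if $i<j$, or if $i=j$ and $a<b$.

A set $G\subseteq I$ is an *equivariant Gröbner basis* of $I$ if, for every nonzero $f\in I$, the monomial $\operatorname{lm}f$ is divisible by $\pi(\operatorname{lm}g)$ for some $g\in G$ and some strictly increasing map $\pi$ of the columns. Then $f\in I$ if and only if $f$ reduces to $0$ by $G$.

**Previous results.** The main theorem of Aschenbrenner and Hillar [AH08] says that for $c=1$ a finite Gröbner basis is computable, so that membership is decidable. Existence and computability for all $c$ are due to Cohen [Co], Hillar–Sullivant [HS], Brouwer–Draisma [BD] and Hillar–Krone–Leykin [HKL]; see also [AH07]. The results were extended to modules [NR, MN], and to more general group actions by Ghosh–Lasota [GLa] and Ghosh–Lopez [GLo].

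These algorithms terminate by well-quasi-ordering arguments, which do not say how many columns are needed. To my knowledge, no primitive recursive bound was known, even for $c=1$. With $c$ part of the input, the lower bound I know of is the EXPSPACE-hardness of ordinary ideal membership [MM].

**New results.** Put $F_0(n)=n+1$ and $F_{p+1}(n)=F_p^{\circ(n+1)}(n)$. Each $F_p$ is primitive recursive.

**Theorem A.** *There is an absolute constant $q$ with the following property. Let $\operatorname{char}K=0$ and $s\ge c$. Let $I\subseteq R$ be the symmetric ideal generated by some polynomials in $R_s$ of degree at most $s$. For $n\geq s$, let $I_n\subseteq R_n$ be generated by their $\mathfrak S_n$-orbits. Put $N=F_{3c+q}(s)$. Then:*

1. *$I\cap R_n=I_n$ for all $n\ge N$;*
2. *the ordinary reduced Gröbner basis of $I_N$ is an equivariant Gröbner basis of $I$.*

Thus the basis of [AH08] is obtained by one classical Gröbner computation, in a number of variables known in advance. For each fixed $c$, its width, degree and cardinality have primitive recursive bounds.

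**Theorem B.** *Over $\mathbb Q$, symmetric ideal membership is primitive recursive for each fixed $c$. With $c$ part of the input, it is Ackermann-complete under primitive recursive reductions, even for differences of monomials.*

In particular, no primitive recursive function of $(c,s)$ can replace $N$ in Theorem A. The binomial case says that reachability in reversible Petri nets with unordered data, proved decidable in [GLa], is Ackermann-complete. I do not treat positive characteristic, and I do not know whether an elementary bound holds for $c=1$.

**Sources of ideas.** Shifts, derivatives and induced modules come from the theory of FI-modules [CEFN, Na]. Stratification by rank comes from Sam–Snowden [SS]. The link between Macaulay growth and Ackermann's function goes back to Moreno Socías [MS]. Section 5 is inspired by Rackoff's shortening of runs [Ra]. Section 7 is a reversible version of the bootstrapping by which Lazić and Totzke [LT] proved Ackermann-hardness of coverability for non-reversible nets with data.

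## 2. Standard tools

A quantity is *tame* in some parameters if it is at most $F_{O(1)}$ of their maximum. Every $O(1)$ is absolute, and in particular independent of $c$ and $K$. A fixed number of compositions and nested for-loops, applied to $F_p$ and to tame functions, gives a function bounded by $F_{p+O(1)}$.

**Linear algebra.** A module over a polynomial ring, a map, or an element is *explicit* if it is given by matrices whose sizes, degrees, grading shifts and number of variables are tame. By the classical bounds [He, Se, Du], kernels, cokernels, solutions of solvable linear systems and Gröbner bases of explicit data can be chosen explicit. Inverting an element costs one variable.

For a module $P$ of dimension at most $\gamma$, put $e_\gamma(P)=\sum_{\dim\mathfrak p=\gamma}\operatorname{length}P_{\mathfrak p}$.

**(M)** *If a submodule $P$ of an explicit module has dimension at most $\gamma$, then $e_\gamma(P)$ is tame.*

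Indeed, take a degree-compatible order. The standard monomials of the ambient module split into a tame number of cones $u\cdot\{\text{monomials in a subset of the variables}\}$. If the leading monomials of $P$ meet a cone, they contain a translate of it. So they meet only cones of dimension at most $\gamma$. The multiplicity of $P$ in dimension $\gamma$, which bounds $e_\gamma(P)$, is therefore at most the number of cones.

**Macaulay and Gotzmann** ([Go], [Gr, §3]). Let $B=K[x_0,\dots,x_c]$ and $b_e=\dim B_e$. The lex segment of codimension $r$ in $B_e$ generates a lex segment in $B_{e+1}$. Its codimension $r^{\langle e\rangle}$ is strictly increasing in $r$. If $V\subseteq B_e$ has codimension $r$, then $B_1V$ has codimension at most $r^{\langle e\rangle}$. If equality holds, then the ideal $(V)$ has a linear resolution, and equality persists in all higher degrees.

Given $(d,r)$, we write $r_d=r$ and $r_{e+1}=r_e^{\langle e\rangle}$.

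**Lemma 2.1.** *Consider a process with states $(d,r,t)$, where $1\le d\le t$ and $r\le b_d$. While $r\ge0$, a step replaces the state by some $(\ell,r_\ell-1,t')$ with $d\le\ell\le t'\le F_p(t)$. Then the process stops, and its final third coordinate is at most $F_{p+c+1}$ of the initial one.*

*Proof.* After one step, $r<b_d$. Let $\mu$ be the least monomial in the lex segment of codimension $r$, where $x_0>\dots>x_c$. The next $\mu$ has degree $\ell$ and is smaller than $\mu x_c^{\ell-d}$. So the vector of exponents of $x_0,\dots,x_{c-1}$ decreases lexicographically.

A run of steps taken from states that share the first $c-i$ exponents increases $t$ to at most $F_{p+i}(t)$. For $i=0$ the run has one step. For the induction, the next exponent takes at most $t+1$ values. Finally, $F_{p+c}(F_p(t))\le F_{p+c+1}(t)$. ∎

## 3. Modules and their localisation

From now on $\operatorname{char}K=0$.

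### 3.1 Modules

Let $A$ be a finitely generated $K$-algebra, placed in degree $0$. A *module over $A$* assigns to each finite set $S$ of columns an $\mathbb N^S$-graded $A\otimes B^{\otimes S}$-module $M(S)$, functorially for injections. We call $|S|$ the *width*. The free module on a homogeneous generator at $S_0$ is $S\mapsto\bigoplus_{S_0\hookrightarrow S}A\otimes B^{\otimes S}$, suitably shifted. Finitely generated modules are Noetherian [NR].

A module has *size at most $s$* if $A$ is a polynomial ring and there is a presentation in which the following are at most $s$: the number $c$, the number of variables of $A$, the numbers and widths of generators and relations, and all degrees. The size of a submodule of a free module is that of the presentation it defines.

The *shift* is $\Sigma M(S)=M(S\sqcup\{*\})$. We call the column $*$ *marked*, and write $\Sigma_eM$ for the part of degree $e$ in it. Adding a column gives the *insertion* map $\iota:B\otimes M\to\Sigma M$.

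Let $\mathrm{Kos}_aM$ be the degree $a$ part of the Koszul complex in the marked column. Its terms are $\bigwedge^pB_1\otimes\Sigma_{a-p}M$. We call $M$

- *$\ell$-acyclic* if $\mathrm{Kos}_aM$ is exact for all $a>\ell$;
- *$\ell$-presented* if $H_0(\mathrm{Kos}_aM)=H_1(\mathrm{Kos}_aM)=0$ for all $a>\ell$.

A module of size at most $s$ is $s$-presented. An $\ell$-presented module is generated in multidegrees $\le\ell$, meaning those with all entries at most $\ell$.

### 3.2 Absorbing columns

For a finite-dimensional graded space $V=\bigoplus V_e$, put
$$M[V](S)=\bigoplus_m\big(M(S\sqcup[m])\otimes V^{\otimes m}\big)_{\mathfrak S_m},$$
where an absorbed column of degree $e$ is paired with $V_e$. This is a module over $A[V]=A\otimes\operatorname{Sym}(\bigoplus_e B_e\otimes V_e)$. That ring carries universal maps $\varphi_e:B_e\to V_e^*\otimes A[V]$.

The functor is exact, commutes with $\Sigma$, and satisfies $M[V][V']=M[V\oplus V']$. It takes a finitely generated free module to an explicit finitely generated free module, without increasing the generating width. Absorbing the marked column defines *contractions*
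$$\theta_e:\Sigma_eM[V]\to V_e^*\otimes M[V],\qquad \theta_e\,\iota(b\otimes x)=\varphi_e(b)\,x .$$
They commute with all operations in the other columns.

Suppose $M$ is a subquotient, stable under permutations of columns, of a module generated in width at most $w$.

**(R)** *Every irreducible constituent of the action of $\mathfrak S_m$ on $m$ columns of degree $e$ has at most $w+b_e$ rows.*

For a free module, this representation is a sum of representations induced from $W\otimes B_e^{\otimes(m-j)}$, where $W$ is a representation of $\mathfrak S_j$ and $j\le w$. So (R) follows from the Littlewood–Richardson rule. Schur–Weyl duality then gives:

**(F)** *A nonzero graded component of $M$ stays nonzero when we absorb columns whose degrees $e$ satisfy $\dim V_e\ge w+b_e$.*

We say that $M$ has *rank at most $r$ in degree $e$* if, for every $V$, the map $\varphi_e$ has rank at most $r$ on the support of $M[V](\emptyset)$. This property passes to subquotients. It always holds for $r=b_e$. For $r=-1$ it means $M=0$.

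### 3.3 Localisation

Fix $w$, $d\ge1$ and $0\le r\le b_d$. All modules that we localise will be subquotients of modules generated in width at most $w$.

Choose $U_e$ of dimension $w+b_e$ for $e<d$, and of dimension $r_e$ for $e\ge d$. For a *level* $\ell\ge d+c+1$, form $A_\ell$ from $A[U_{\le\ell}]$ as follows: for $d\le e\le\ell$, adjoin the entries of a generic map $\chi_e:U_e^*\to B_e$ and invert $\det(\varphi_e\chi_e)$. Put
$$M^\ell=\big(M[U_{\le\ell}]\otimes_{A[U_{\le \ell}]} A_\ell\big)_{\ge d}.$$
The subscript means that we retain only multidegrees with all entries at least $d$, and only insertions from $B_{\ge d}$.

The passage from $M^\ell$ to $M^{\ell'}$ is an exact functor, consisting of further absorption and localisation. We call it *raising the level*, and write $M^\infty$ for the direct limit. Raising commutes with all constructions below. It therefore preserves vanishing, injectivity and exactness.

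Let $J_d=\ker\varphi_d$, a direct summand of $A_\ell\otimes B_d$. Let $J$ be the ideal it generates in $A_\ell\otimes B$. For a module $X$ at level $\ell$ with contractions, put
$$\nabla X=\ker(\theta_d:\Sigma_dX\to U_d^*\otimes X).$$
Insertion along $\chi_d(\varphi_d\chi_d)^{-1}$ splits $\theta_d$ naturally. So $\nabla$ is exact and is a direct summand of $\Sigma_d$. The projection onto $\nabla X$ sends $\iota(b\otimes x)$ to $\iota(b'\otimes x)$, where $b'$ is the $J_d$-component of $b$.

**Lemma 3.1.** *Let $E$ be finitely generated.*

*(a) If $E$ has rank at most $r$ in degree $d$, then $\nabla^jE^\ell=0$ for $j\gg0$.*

*(b) If $E^\ell=0$, then $E$ has rank at most $r_\ell-1$ in degree $\ell$.*

*Proof.* (a) Let $E'=E[U_{\le\ell}]\otimes A_\ell$, generated in width at most $w'$. Choose $V$ large enough for (F) in degree $d$ and in all degrees occurring in the generators of $E'$.

On the support of $E'[V](\emptyset)$, the $U$-part of $\varphi_d$ already has rank $r$. So its $V$-part vanishes on $J_d$. Hence some power $(J_d\otimes V_d)^m$ kills this finitely generated module. By (F), inserting $m$ elements of $J_d$ kills the generators of $E'$, and hence all of $E'$.

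Now $\Sigma_d^jE'$ is spanned by elements in which at least $j-w'$ marked columns were inserted. Their projections to $\nabla^jE'$ vanish for $j\ge w'+m$.

(b) Apply (F) in the degrees below $d$. It shows that $E[U_d\oplus\dots\oplus U_\ell]$ vanishes in all multidegrees once the $\chi_e$ are adjoined and the determinants inverted. So no point in the support of any $E[V'](\emptyset)$ has $\operatorname{rank}\varphi_e\ge r_e$ for all $d\le e\le\ell$. Otherwise we could choose $U_e\subseteq V'_e$ and $\chi_e$ making the determinants nonzero.

Suppose a point $\varphi$ in the support of $E[V](\emptyset)$ has $\operatorname{rank}\varphi_\ell\ge r_\ell$. Form $V'$ by adding $B_{\ell-e}\otimes V_\ell$ to $V_e$ for $d\le e<\ell$. Multiplication in the absorbed columns gives compatible surjections $A[V']\to A[V]$ and $E[V'](\emptyset)\to E[V](\emptyset)$. Thus $\varphi$ gives a point $\varphi'$ in the support of $E[V'](\emptyset)$ with $B_{\ell-e}\ker\varphi'_e\subseteq\ker\varphi_\ell$. Macaulay's bound forces $\operatorname{rank}\varphi'_e\ge r_e$ for $d\le e\le\ell$, a contradiction. ∎

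Let $\bar A_\ell$ be the quotient of $A_\ell$ by the entries of $\varphi_e(J_e)$ for $d\le e\le\ell$. Put $Q=(\bar A_\ell\otimes B/J)_{\ge d}$.

**Lemma 3.2.** *For $d\le e\le\ell$, the map $\varphi_e:Q_e\to\bar A_\ell\otimes U_e^*$ is an isomorphism. Every $Q_e$ is projective of rank $r_e$. The Koszul complex of $Q$ is split exact in degrees above $\ell$. The map $\bar A_\ell\to\bar A_\infty$ is faithfully flat.*

*Proof.* The map $\varphi_e$ is onto. By Macaulay and Nakayama, $Q_e$ is locally generated by $r_e$ elements. So $\varphi_e$ is an isomorphism.

By Gotzmann, every fibre of $Q$ has Hilbert function $(r_e)$ and is defined by an ideal with a linear resolution. Since $Q_{d+1}$ is projective, the linear syzygies of a fibre lift locally. They generate all its syzygies, so $Q$ is flat. In degrees above $\ell$, the Koszul complex is a bounded complex of projectives that is exact on fibres. It is therefore split exact.

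Finally, $\operatorname{Spec}\bar A_{\ell+1}$ is an open subset of a vector bundle over $\operatorname{Spec}\bar A_\ell$. It meets every fibre because $Q_{\ell+1}$ has rank $\dim U_{\ell+1}$. ∎

### 3.4 Induced modules

A *$Q$-module* is a module $H$ at level $\ell$, with contractions, on which insertion of $J_d$ is zero. Then insertion of $J$ is zero. Contracting shows that $H$ is a module over $\bar A_\ell$, and tensor products with $Q$ are taken over this ring. Put
$$\Delta H=\operatorname{coker}(\iota:Q\otimes H\to\Sigma H).$$
This is a $Q$-module with an additional action of $B$ in the marked column.

By Lemma 3.2, $\theta_e$ gives a left inverse of $\iota$ in marked degrees $e\le\ell$. Two consequences follow:

- $\nabla H\cong(\Delta H)_d$.
- At level $\infty$ the map $\iota$ is always injective, so $\Delta$ is exact there.

Call $H$ *induced* if $\Delta^kH=0$ for some $k$ and $\iota:Q\otimes\Delta^mH\to\Sigma\Delta^mH$ is injective for all $m$. Then $\Delta H$ and $\nabla H$ are induced too.

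**Lemma 3.3.** *Let $Z$ be induced, and let $Z_0(S)=Z(\emptyset)\otimes Q^{\otimes S}\subseteq Z(S)$.*

*(a) The map $Z\to Z^\infty$ is injective.*

*(b) Let $Y\subseteq Z$ be a sub-$Q$-module with $\Delta Y^\infty=0$. Then $Y\subseteq Z_0$ and $Y^\infty(\emptyset)=\kappa(Y)\otimes_{\bar A_\ell}\bar A_\infty$. Here $\kappa(Y)\subseteq Z(\emptyset)$ is spanned by the coefficients $(1\otimes\lambda)y$, for $y\in Y(S)$ and linear forms $\lambda$ on $Q^{\otimes S}$.*

*Proof.* We first show that $z\in Z(S)$ lies in $Z_0$ if its image in $\Delta Z$ vanishes whichever column is marked. Marking column $1$ gives $z\in Q\otimes Z(S\setminus1)$. Insertion is injective on $\Delta Z$, so the coefficients of $z$ in $Z(S\setminus1)$ satisfy the same hypothesis. Now induct on $|S|$.

(a) By induction on $k$, the map $\Delta Z\to\Delta Z^\infty$ is injective. So the kernel of $Z\to Z^\infty$ lies in $Z_0$. But $Z_0$ embeds in $Z_0^\infty=Z_0\otimes\bar A_\infty$ by faithful flatness.

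(b) By (a) applied to $\Delta Z$, the image of $Y$ in $\Delta Z$ is zero. So $Y\subseteq Z_0$. The module $Y^\infty(\emptyset)$ is spanned by the results of contracting all columns of elements of $Y$. These span $\kappa(Y)\otimes\bar A_\infty$, since every $\varphi_e$ is an isomorphism over $\bar A_\infty$. ∎

## 4. Bounding syzygies

For a module $X$ at level $\ell$ with contractions, we define a complex $C(X)$. Let $g_1,\dots,g_{b_d}\in J_d$ be the projections of the monomials of $B_d$. Let $\varepsilon_u$ be the standard basis of $K^{b_d}$. Put
$$C^i(X)=\big(\nabla^iX\otimes(K^{b_d})^{\otimes i}\otimes\mathrm{sgn}\big)_{\mathfrak S_i}.$$
The differential inserts $\sum_ug_u\otimes\varepsilon_u$ as a new first marked column. Its square is symmetric in the two new columns, hence zero.

Consider the alternating sum, over the marked columns, of the maps that unmark the column and apply $\varepsilon_u^*$ to its vector. This is a homotopy between insertion of $g_u$ and zero. So every $H^i(C(X))$ is a $Q$-module. The module $H^0(C(X))$ is the submodule of $X$ killed by insertion of $J_d$.

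Let $M$ have size at most $s$, and assume $w\le s\le\ell$. Put $X=\nabla^jM^\ell$. The constituents of $(K^{b_d})^{\otimes i}\otimes\mathrm{sgn}$ have Young diagrams with at most $b_d$ columns. So (R) gives
$$C^i(X)=0\quad\text{for }i>b_d(w+b_d).\tag{1}$$

**Lemma 4.1.** *Let $H=H^i(C(X))$. Tameness refers to $(s,\ell,j)$.*

*(a) For some tame $k$, the module $\Delta^kH$ vanishes in multidegrees $\le\ell$, marked columns included.*

*(b) If $H$ is $\ell$-presented, then $\Delta^kH=0$. After raising to a tame level $\ell'$, the module $H$ is induced and $\ell'$-acyclic.*

*Proof.* (a) Take $\dim V_e=w+b_e$ for $d\le e\le\ell$, and $V_e=0$ otherwise. Absorption commutes with the construction of $H$. So $H[V](\emptyset)$ is an explicit $A_\ell[V]$-module. It is generated by elements with fewer than $k$ columns absorbed into $V$, for a tame $k$.

By (F), in multidegrees $\le\ell$ the module $H$ is spanned by iterated insertions into elements of width less than $k$. Among any $k$ columns of such an element, one was inserted. This proves (a).

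(b) Since $H$ is generated in multidegrees $\le\ell$, we have $\Delta^kH=0$. Each $\Delta^mH$ is $\ell$-presented in its unmarked columns, because a cokernel of a map of $\ell$-presented modules is $\ell$-presented. Consider the statement

$(P_m)$: the Koszul complex of $\Delta^mH$ in each marked column is exact in degrees above the current level.

Statement $(P_k)$ is trivial. Assume $(P_{m+1})$ at level $\ell$ and put $Z=\Delta^mH$. Let $Z'$ and $Z''$ be the kernel and image of $Q\otimes Z\to\Sigma Z$. Koszul homology in the new column, in any degree above $\ell$, gives exact sequences
$$H_2(\Delta Z)\to H_1(Z'')\to H_1(\Sigma Z),\qquad H_1(Z'')\to H_0(Z')\to H_0(Q\otimes Z).$$
The first gives $H_1(Z'')=0$, and the second then gives $H_0(Z')=0$. So $Z'$ is generated in degrees at most $\ell$ in the new column. In those degrees $\iota$ is injective. Hence $Z'=0$, and
$$0\to Q\otimes Z(S)\to Z(S\sqcup\{*\})\to\Delta Z(S)\to0\tag{2}$$
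is exact.

Suppose $m\ge1$. Then $Z(\emptyset)$ is an explicit module over $A_\ell\otimes B^{\otimes m}$. Its Koszul homology in a marked column is explicit and is killed by that column's variables. It therefore vanishes above a tame degree $\ell'\ge\ell$. By (2), $(P_{m+1})$, flatness of $Q$ and induction on $|S|$, the same holds for every $Z(S)$. Raising the level to $\ell'$ gives $(P_m)$.

After $k$ rounds we have (2) for all $m$, so $H$ is induced. Finally, take Koszul homology of (2) for $m=0$ in the column $*$. Lemma 3.2 and $(P_1)$ show that $H$ is acyclic above the final level. ∎

**Proposition 4.2.** *Suppose that $\nabla X$ is $\ell$-acyclic, where $X=\nabla^jM^\ell$.*

*(a) After raising to a level $\ell'$ tame in $(s,\ell,j)$, the module $X$ is $\ell'$-acyclic. Moreover, $H^0(C(X))$ is then induced and is killed by a tame power of $\Delta$.*

*(b) There is $j_0$, tame in $(s,\ell)$, such that for $j\ge j_0$ the module $X$ is already $\ell$-acyclic.*

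*Proof.* Let $a>\ell$. For $i\ge1$, the module $C^i(X)$ is a summand of a sum of copies of $\nabla^iX$. So $\mathrm{Kos}_aC^i(X)$ is exact. The total complex of $\mathrm{Kos}_aC(X)$ is therefore quasi-isomorphic to $\mathrm{Kos}_aX$. Writing $H^i=H^i(C(X))$, we obtain a spectral sequence
$$E_2^{-p,i}=H_p(\mathrm{Kos}_aH^i)\ \Longrightarrow\ H_{p-i}(\mathrm{Kos}_aX).$$
Since $X$ is $\ell$-presented, the abutment vanishes for $p-i\le1$.

Suppose $H^{i'}$ is $\ell$-acyclic for all $i'>i$. Then no nonzero differential enters or leaves $E^{0,i}$ or $E^{-1,i}$. These terms therefore vanish, so $H^i$ is $\ell$-presented.

(a) Descend on $i$ from the bound (1), applying Lemma 4.1(b) each time. In the end every $H^i$ is induced and acyclic. The spectral sequence then shows that $X$ is acyclic.

(b) We have $H^i=\nabla^jH^i(C(M^\ell))$. By Lemma 4.1(a), these modules vanish in multidegrees $\le\ell$ once $j$ is at least a tame $j_0$. In the descending induction each $H^i$ is also $\ell$-presented, hence zero. No raising is needed. ∎

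**Theorem 4.3.** *A module $M$ of size at most $s$ is $F_{c+O(1)}(s)$-acyclic.*

*Proof.* The Koszul homology of $\Sigma M$ is finitely generated as a module over $A\otimes B$, and is killed by $B_{>0}$. So it is finitely generated as a module over $A$. Take $w=s$. We maintain the invariant
$$\bigoplus_{a>d}H_*(\mathrm{Kos}_aM)\ \text{ has rank at most }r\text{ in degree }d.$$
It holds initially with $(d,r)=(s,b_s)$.

Localise with $\ell=d+c+1$. By Lemma 3.1(a), $\nabla^jM^\ell$ is $\ell$-acyclic for $j\gg0$. By Proposition 4.2(b), this holds for $j=j_0$. After $j_0$ applications of Proposition 4.2(a), the module $M^{\ell'}$ is $\ell'$-acyclic, with $\ell'$ tame in $d$.

Lemma 3.1(b) now gives the invariant for $(\ell',r_{\ell'}-1)$. By Lemma 2.1 we reach $r=-1$ with $d\le F_{c+O(1)}(s)$. ∎

**Corollary 4.4.** *Let $\mathcal F\to M$ be a map from a free module, with all data of size at most $s$. Its kernel $L$ has size at most $F_{c+O(1)}(s)$.*

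*Proof.* The source, target and cokernel are $\ell$-acyclic for $\ell=F_{c+O(1)}(s)$. Hence so is $L$, and it is generated in multidegrees $\le\ell$.

Take $\dim V_e=s+b_e$ for $e\le\ell$. The kernel $L[V](\emptyset)$ is explicit in $\ell$. As in Lemma 4.1(a), it follows that $L$ is generated in a width tame in $\ell$. In each of these widths it is an explicit kernel. ∎

## 5. Shortening sequences of operators

**Theorem 5.1.** *Let $L_0$ be a submodule of size at most $s$ of a free module $\mathcal F$. Let $\psi_1,\dots,\psi_m$ be operators on submodules of $\mathcal F$. Suppose that each of them satisfies, for all $L\subseteq L'$:*

1. *$L\subseteq\psi L\subseteq\psi L'$;*
2. *$\psi L'/\psi L$ is a subquotient of $(L'/L)\oplus\Sigma_e(L'/L)$ for all large $e$;*
3. *if $L$ has size at most $t$, then $\psi L$ has size at most $F_p(t)$.*

*Then some subsequence of length at most $F_{\max(p,c)+c+O(1)}(s)$ has the same result on $L_0$ as $\psi_m\cdots\psi_1$.*

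*Proof.* For $W\subseteq[m]$, let $L_i^W$ be the result of applying to $L_0$, in order, the $\psi_u$ with $u\in W$ and $u\le i$. Put $L_i=L_i^{[m]}$, and define the *errors* $E_i^W=L_i/L_i^W$. Enlarging $W$ replaces each error by a quotient.

We maintain the invariant that all errors have rank at most $r$ in degree $d$. It holds initially with $W=\emptyset$ and $(d,r)=(s,b_s)$. Take $w=s$.

Call a quantity *bounded* if it is at most $F_{\max(p,c)+O(1)}$ of the current parameters $s,\ell,|W|$. It suffices to enlarge $W$ and raise $\ell$, both boundedly, so that all $(E_i^W)^\ell$ vanish. Lemmas 3.1(b) and 2.1 then finish the proof.

**Ambient modules.** Every error embeds in $M=\bigoplus_{i\in W\cup\{0\}}\mathcal F/L_i^W$, which has bounded size. By Theorem 4.3 and Proposition 4.2(a), at a bounded level the module $H=H^0(C(M^\ell))$ is induced, with $\Delta^kH=0$ for a bounded $k$.

If $E\subseteq M$ and $\nabla^{j+1}E^\ell=0$, then insertion of $J_d$ kills $\nabla^jE^\ell$. Hence
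$$\nabla^jE^\ell\subseteq\nabla^jH.\tag{3}$$
We have $\nabla^jH=0$ for $j\ge k$. So Lemma 3.1(a) and descending induction give $\nabla^k(E_i^W)^\ell=0$ for all $i$.

**Claim.** *Let $j,n$ be bounded. Suppose that $\nabla^{j+1}(E_i^W)^\ell=0$ and $\Delta^{n+1}\nabla^j(E_i^W)^\infty=0$ for all $i$. Then there is $W'\supseteq W$ of bounded cardinality with $\Delta^n\nabla^j(E_i^{W'})^\infty=0$ for all $i$.*

Grant the claim, and suppose its first hypothesis holds for some $j$. By (3) and exactness of $\Delta$ at level $\infty$, the second holds for a bounded $n$. Apply the claim for $n,n-1,\dots,0$, recomputing $M$, $H$ and the level each time. We obtain $\nabla^j(E_i^W)^\infty=0$. By (3) and Lemma 3.3(a), $\nabla^j(E_i^W)^\ell=0$. Descending on $j$ gives $(E_i^W)^\ell=0$, as required.

**Proof of the claim.** Put
$$Z=\Delta^n\nabla^jH,\qquad\Lambda=A_\ell\otimes B^{\otimes n},\qquad\Phi(E)=(\Delta^n\nabla^jE^\infty)(\emptyset).$$
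Then $Z$ is induced, and $Z(\emptyset)$ is an explicit $\Lambda$-module.

Consider the modules $E$ satisfying the two vanishing hypotheses. They are closed under subquotients, finite sums, and $\Sigma_e$ for $e\ge d$. On this class $\Phi$ is exact, and
$$\Phi(\Sigma_eE)=Q_e\otimes\Phi(E).\tag{4}$$
Also, $\Phi(E)=0$ implies $\Delta^n\nabla^jE^\infty=0$, because insertion is surjective on the latter module.

For $W'\supseteq W$, let $Y$ be the image of $\Delta^n\nabla^j(L_i^{W'}/L_i^W)^\ell$ in $Z$. Lemma 3.3(b) applies to $Y$. Put $P_i^{W'}=\kappa(Y)\subseteq Z(\emptyset)$ and $P_i=P_i^{[m]}$. These are $\Lambda$-submodules, and
$$\Phi(E_i^{W'})=(P_i/P_i^{W'})\otimes\bar A_\infty.\tag{5}$$
They have three properties.

(i) *$P_i^{W'}$ is explicit in the current parameters and the size of $L_i^{W'}$.* Indeed, $Y$ is a quotient of $\Sigma^n\Sigma_d^j(\mathcal F')^\ell$, where $\mathcal F'$ is a free cover of $L_i^{W'}$. So $Y$ has explicit generators, and their coefficients generate $\kappa(Y)$.

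(ii) *If $i\in W'$, then $\dim P_i/P_i^{W'}\le\dim P_{i-1}/P_{i-1}^{W'}$.* By hypothesis 2, (4), (5) and faithful flatness, the annihilator of the second quotient kills the first.

(iii) *If $i\notin W'$, then $P_{i-1}\subseteq P_i$ and $P_i^{W'}=P_{i-1}^{W'}$.* This follows from hypothesis 1.

Suppose $\dim P_i/P_i^{W'}\le\gamma$ for all $i$. This holds initially with $W'=W$ and $\gamma=\dim\Lambda$.

The set $W'$ cuts the positions into $|W'|+1$ intervals. On each, the modules $P_i/P_i^{W'}$ form an increasing chain inside one explicit module. By (M), only boundedly many $i\notin W'$ have $\dim P_i/P_{i-1}=\gamma$. Add these positions to $W'$. By (ii), (iii) and induction on $i$, all the new quotients $P_i/P_i^{W'}$ have dimension less than $\gamma$.

After $\dim\Lambda+1$ rounds all these quotients vanish. By (5), the claim follows. ∎

**Corollary 5.2.** *If $L\subseteq\mathcal F$ has size at most $s$ and $t$ is a variable of $A$, then $L:t^\infty$ has size at most $F_{2c+O(1)}(s)$.*

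*Proof.* Take every operator to be $\psi L=L:t$. Multiplication by $t$ embeds $\psi L'/\psi L$ in $L'/L$. Corollary 4.4 gives hypothesis 3 with $p=c+O(1)$.

By Noetherianity, $L:t^\infty=\psi^mL$ for some $m$. By Theorem 5.1 we can take $m\le F_{2c+O(1)}(s)$. Now apply Corollary 4.4 to $t^m:\mathcal F\to\mathcal F/L$. ∎

## 6. Proof of Theorem A

Let $T(S)=B^{\otimes S}$ and $A=K[x_1,\dots,x_c]$. For a submodule $L\subseteq T$, let $\tilde L\subseteq A\otimes T$ be obtained from $\Sigma L$ by setting $x_0=1$ in the marked column. For a monomial $b\in A$, define
$$\partial_bL=\Big\{h:\ b\otimes h+\sum_{b'<b}b'\otimes h_{b'}\in\tilde L\ \text{ for some }h_{b'}\Big\},$$
using the lexicographic order with $x_1<\dots<x_c$. We check the hypotheses of Theorem 5.1.

Hypothesis 1 is clear.

For hypothesis 2, the module $\partial_bL'/\partial_bL$ is a subquotient of $\tilde L'/\tilde L=\varinjlim_e\Sigma_e(L'/L)$, where the transition maps multiply by $x_0$. It is finitely generated, so it is a subquotient of $\Sigma_e(L'/L)$ for all large $e$.

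For hypothesis 3, consider the initial module $\bigoplus_bb\otimes\partial_bL$. It is obtained from $\tilde L$ by taking top-degree forms in $x_c,\dots,x_1$ successively. Each of these $c$ operations consists of homogenising the generators with a new variable $t$, saturating by $t$, and setting $t=0$. By Corollary 5.2, the initial module has size at most $F_{2c+O(1)}$ of the size of $L$. Split its generators into components $b'\otimes h$. Then $\partial_bL$ is generated by the $h$ with $b'\mid b$. So hypothesis 3 holds with $p=2c+O(1)$, uniformly in $b$.

We may assume that the given generators of $I$ are linearly independent, so their number is tame in $s$. Homogenise them in each of the $s$ columns. They generate a submodule $L_0\subseteq T$ of tame size. The dehomogenisation of $L_0([n])$ is $I_n$, where we put $I_n=0$ for $n<s$.

After dehomogenising, $\partial_b$ takes the ideal of leading coefficients at $b$ in the last column. Write $b(i)$ for the monomial $b$ placed in column $i$. Induction on $n$ gives
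$$b_1(1)\cdots b_n(n)\in\operatorname{in}(I_n)\iff(\partial_{b_1}\cdots\partial_{b_n}L_0)(\emptyset)=K$$
for monomials $b_1,\dots,b_n\in A$.

Let $0\ne f\in I$. Choose $n$ with $f\in I_n$, and write $\operatorname{lm}f=b_1(1)\cdots b_n(n)$. By Theorem 5.1, for a suitable absolute $q$ there are $i_1<\dots<i_m$ with $m\le N$ such that
$$b_{i_1}(1)\cdots b_{i_m}(m)\in\operatorname{in}(I_m)\subseteq\operatorname{in}(I_N).$$
This monomial is divisible by $\operatorname{lm}g$ for some $g$ in the reduced Gröbner basis of $I_N$. An increasing map $\pi$ extending $u\mapsto i_u$ satisfies $\pi(\operatorname{lm}g)\mid\operatorname{lm}f$. This proves part 2.

Now let $0\neq f\in I\cap R_{n'}$ with $n'\ge N$, and choose $g,\pi$ as above. Then $\operatorname{lm}(\pi g)\in R_{n'}$. Since the order is lexicographic, $\pi g\in R_{n'}$. So $\pi g=\sigma g$ for some $\sigma\in\mathfrak S_{n'}$, and $\pi g\in I_{n'}$. Reduce $f$ by $\pi g$ and induct on the leading monomial. This proves part 1. ∎

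The upper bounds in Theorem B follow. To test $f\in R_n$, decide ordinary membership in $I_{\max(n,N)}$.

## 7. The lower bound

### 7.1 Nets and loops

A *net* has finitely many *global places*, which are single variables, and *data places*, which are rows of variables $p_x$. The columns $x$ are called *data*. Configurations are monomials. A *rule* $m\leftrightarrow m'$ replaces a factor, in either direction, for any choice of its data subject to specified equalities and inequalities. Some global places are *states*, and each side of a rule contains exactly one state.

Two configurations are connected if and only if their difference lies in the ideal generated by all instances of the binomials $m-m'$ [MM]. A global place $g$ can be encoded as a row with the relation $g_1-g_2$. It therefore suffices to prove that connectivity is Ackermann-hard.

A *yardstick* $O_N$ is the pair of rules $s_i\leftrightarrow t_ia_i^N$ for $i=1,2$, where $s_i,t_i$ are states. Given a yardstick, a *loop* from state $\rho$ to state $\rho'$, with a set of *moves* $m\to m'$, consists of the rules
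$$\rho\leftrightarrow s_1z,\quad t_1z\leftrightarrow\sigma,\quad\sigma a_1m\leftrightarrow\sigma a_2m',\quad\sigma\leftrightarrow t_2z',\quad s_2z'\leftrightarrow\rho'.$$
Here the state $\sigma$ and the places $z,z'$ are new. The places $a_i$ are empty outside loops. Crossing the loop performs exactly $N$ moves, counted with sign. An excursion that returns to the end it entered performs $0$ moves, counted with sign.

### 7.2 Amplifying yardsticks

Consider a net $\Gamma$ with input places $s_i,t_i,a_i$ and output places $S_i,T_i,A_i$. Let $H$ be a monomial containing no states and none of these places.

We say that $(\Gamma,H)$ *converts $N$ to $Y$* if the following holds for every configuration $e$ of the output places with one state. In $\Gamma\cup O_N$, the configurations with an output state that are connected to $He$ are exactly the $He'$ with $e'$ connected to $e$ by $O_Y$. Moreover, the connecting paths need only use data occurring in $H$.

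Since there is only one state token, such a pair can replace $O_Y$ in any net. In particular, conversions compose.

**Lemma 7.1.** *One can construct, primitive recursively in $k$, a net $\Gamma_k$ with the following property. Whenever $1\le N<Y\le F_k(N)$, there is a monomial $H(N,Y)$ such that $(\Gamma_k,H(N,Y))$ converts $N$ to $Y$. It uses at most $k(Y-N)$ data, has exponents at most $Y$, and is computable in space $O_k(\log Y)$.*

*Proof.* For $\Gamma_0$, take $H=1$, the rules $S_i\leftrightarrow\rho_iA_i$, and loops from $\rho_i$ to $T_i$ with the move $1\to A_i$.

For the induction step, put $N_0=N$ and $N_{l+1}=\min(F_k(N_l),Y)$. Let $n$ be least with $N_{n+1}=Y$. Then $n\le N$. A chain of copies $0,\dots,n$ of $\Gamma_k$, with monomials $H(N_l,N_{l+1})$ on disjoint data sets $X_l$, converts $N$ to $Y$. We simulate this chain by one net that does not depend on $n$, $N$ or $Y$.

Give copy $l$ a new *home* datum $h_l$. Store its global places, other than its outputs, as data places at $h_l$. The outputs of copy $l<n$ are the inputs stored at $h_{l+1}$. The outputs of copy $n$ stay global. Permanent flag tokens identify the homes, the first home, the last home and the non-last homes. Each datum in $X_l\cup\{h_l\}$ receives the *tag* $p^lq^{N-l}$. This defines $H(N,Y)$, and its bounds follow by induction.

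Add a new idle state to every side of a rule that now has no global state. Implement the yardstick of copy $0$ by loops that add tokens at the first home. Every other rule of the chain is an instance of one of finitely many rules with *guards* of two kinds:

- two data have equal tags;
- the tag of one datum is the successor of the tag of another.

To execute a guarded rule, first put distinct marker tokens on its data. Then check the guards in private states. In a last step, remove the markers and apply the rule.

Equality of tags at distinct marked data $x,y$ is checked by a loop with moves
$$p_xp_y\to p'_xp'_y,\qquad q_xq_y\to q'_xq'_y,$$
followed by a loop with the opposite moves. It is possible to perform $N$ such moves exactly when both data are tagged and the tags agree. At either end of the check the primed places are empty, so the tags are restored. For the successor guard, change one $p$ to $q$ before the check and change it back afterwards.

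An excursion from either end of this construction either returns without changing anything or performs a legal instance of the rule. So the new net $\Gamma_{k+1}$ simulates the chain exactly. ∎

### 7.3 Building the monomials

The monomial $H(N,F_k(N))$ is too large to be written down by a reduction. The net will build it.

**Counters.** With a yardstick $O_Y$, store a counter $0\le n\le Y$ as $u^n\bar u^{Y-n}$. Increments and decrements are rules. A zero test is a loop $\bar u\to\bar u'$ followed by a loop $\bar u'\to\bar u$. A single loop creates or destroys a counter with value $0$. A fixed number of counters can therefore simulate a deterministic computation in space $O(\log Y)$.

In the configuration graph of a deterministic program, a connected component has at most one halting configuration. If it has one, every configuration in the component leads to it. So allowing reverse steps creates no wrong answers.

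To use the value of a function, compute it while retaining the input, use the result, and uncompute with a second copy of the program, as in [Be]. Test at both ends that the work counters are zero. The halting configuration determines the input, so this procedure leaves no trace.

Consequently, the net can execute any *script*. By this we mean a sequence of rules from a fixed finite set, of length polynomial in $Y$, whose $t$-th term is computable in space $O(\log Y)$. The position $t$ is kept in counters, and is counted back to zero after the last term.

**The script for a monomial.** Suppose $H$ uses $J$ data. For $j=1,\dots,J$, do the following.

1. Put a marker on an arbitrary datum $y$.
2. Perform $j-1$ moves $\tau_x\to\tau'_x$ with $x\ne y$, and then $j-1$ opposite moves.
3. Add at $y$, one token at a time, the $j$-th column of $H$ and the auxiliary tokens $\tau v^j\bar v^{J-j}$.
4. Remove the marker.

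Going forwards, step 2 can be completed only if $y$ differs from all earlier data. Going backwards, step 3 can be completed only at the $j$-th datum, since the monomials $v^j\bar v^{J-j}$ form an antichain under divisibility. Incomplete attempts can only be undone. So the script connects the empty monomial only to renamings of $H$ with its auxiliary tokens, and conversely.

**Stages.** Take two disjoint copies of $\Gamma_k\cup O_N$, called *sides*. Suppose one side holds $H(N,Y)$ with its auxiliary tokens, and the other is empty. A *stage* has two halves.

- Using the first side as $O_Y$, create counters, run the script for $H(N,Y+1)$ on the second side, and destroy the counters.
- Using the second side as $O_{Y+1}$, create counters, run the script for $H(N,Y)$ backwards on the first side, and destroy the counters.

The sides then exchange roles. The programs read the length of the current yardstick from the capacity of a counter, and $N$ is built into the rules. They refuse to run scripts for values outside $(N,F_k(N)]$.

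Start with the small monomial $H(N,N+1)$. By the preceding analysis, the configurations between stages that are connected to the initial one hold exactly the monomials $H(N,Y)$ with $N<Y\le F_k(N)$, up to renaming.

### 7.4 The reduction

The following standard problem is Ackermann-complete [Sc]: given $n$ and a deterministic counter machine, does it halt from zero counters with all counters bounded by $F_n(n)$?

Take $k=N=n$. Between stages, allow the net to create counters with the current yardstick and to run the machine on them. Let halting lead to a state $\mathrm{acc}$. Add the rules $\mathrm{acc}\cdot z\leftrightarrow\mathrm{acc}$ for every non-state place $z$.

The initial configuration is connected to the monomial $\mathrm{acc}$ if and only if the machine halts with counters bounded by some $Y\le F_n(n)$. The construction is primitive recursive. This completes the proof of Theorem B. ∎
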